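\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\GH}{\mathcal{GH}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

\title[Procesi bundle and Science Fiction]{On the Procesi bundle over Grassmannians and the Science Fiction conjectures}
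\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Borel--Weil--Bott theorem for the Procesi bundle. Restrict this bundle to a Grassmannian of socle subspaces in the Hilbert scheme of the plane, and twist it by any Schur functor of the tautological subbundle. The cohomology is then concentrated in a single explicit degree. As a consequence, the $N!/k$-theorem extends from one removed corner to any number of removed corners, and from projective spaces to all Schubert varieties in Grassmannians. This proves the extended Science Fiction conjecture of Kim and Oh, as well as their conjecture on the Schur positivity of Macdonald piece polynomials. We also show that the Garsia--Haiman modules of the successors of a diagram form a Boolean configuration, and we prove the conjectures of Bergeron, Bergeron, Garsia, Haiman and Tesler on the dimension and the character of the module of a Young diagram with one hole.
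\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{The $\frac{N!}{k}$-theorem and the conjectures around it}

Put $\bar z_i=(x_i,y_i)$. For a Young diagram $\nu\vdash N$ let $\GH_\nu\subset\C[\bar z_1,\dots,\bar z_N]$ be the \emph{Garsia--Haiman module}, the span of the partial derivatives of
\[
\Delta_\nu=\det\big(x_i^ay_i^b\big)_{1\le i\le N,\ (a,b)\in\nu}.
\]
By Haiman's theorem \cite{Ha}, it is a regular representation of $\Sg_N$, and its bigraded Frobenius characteristic is the modified Macdonald polynomial $\Ht_\nu$. The variables $q$ and $t$ record the degrees in $x$ and $y$. The \emph{weight} of a cell $(a,b)$ is $q^at^b$, and $T_\nu$ is the product of the weights of the cells of $\nu$.

Fix $1\le r<k$ and put $d=k-r$. Let $\lambda\vdash N+r$, and let $c_1,\dots,c_k$ be distinct corners of $\lambda$, numbered in any order, with weights $w_1,\dots,w_k$. For an $r$-element subset $S\subset[k]=\{1,\dots,k\}$ put $\nu_S=\lambda\setminus\{c_i: i\in S\}$.

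For $r=1$, the \emph{Science Fiction} of Bergeron and Garsia \cite{BG} predicted the character of the intersection of the $k$ modules $\GH_{\nu_S}$, and its dimension $N!/k$. The Schur positivity of the predicted character for $k=2$ is Butler's conjecture. It was proved by Guo, Kang and Xiong \cite{GKX} and, by means of fusion products, by Khoroshkin and Makedonskyi \cite{KM}. The latter paper also gives the lower bound $N!/k$ for $k\le3$, and \cite{KM2} treats two-row diagrams. Guo, Kang, Su and Xiong \cite{GKSX} then proved the character formula and the $N!/k$-conjecture for all $k$. They also showed that the $k$ modules form a Boolean configuration.

All of these results concern the removal of a single corner. As far as we know, the following problems have remained open.
\begin{itemize}
\item For arbitrary $r$, Kim and Oh \cite[Conjecture 2.3]{KO} conjectured the characters of a family of intersections of the $\GH_{\nu_S}$, indexed by the partitions inside the $r\times d$ rectangle. They also conjectured that their \emph{Macdonald piece polynomials} are Schur positive up to sign \cite[\S1.4]{KO}.
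\item Bergeron and Garsia \cite{BG} observed the Boolean behaviour also for the diagrams obtained by \emph{adding} a cell to a fixed diagram.
\item Bergeron, Bergeron, Garsia, Haiman and Tesler \cite[Conjectures I.2, I.3]{BBGHT} conjectured the dimension and the character of the module obtained by removing an \emph{arbitrary} cell.
\end{itemize}
We solve these problems with the help of one cohomological theorem.

\subsection{The Procesi bundle on Grassmannians}

Let $R=\C[x,y]$, let $H_N$ be the Hilbert scheme of $N$ points in the plane, and let $\cP=\cP_N$ be the Procesi bundle on it (see \S\ref{sec:recall}). Take an ideal $I\subset R$ of colength $N+r$ and a $k$-dimensional subspace $W\subset R/I$ killed by $x$ and $y$. The map $K\mapsto I+K$ embeds the Grassmannian
\[
\Gamma=\Gr(r,W)
\]
into $H_N$. We write $K$ also for the tautological subbundle on $\Gamma$. In the main example $I$ is the monomial ideal $I_\lambda$, and $W$ is spanned by the monomials $e_1,\dots,e_k$ of the chosen corners. The coordinate points of $\Gamma$ are then the ideals $I_{\nu_S}$.

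For a dominant weight $\beta=(\beta_1\ge\dots\ge\beta_r)\in\Z^r$ let $S_\beta$ be the Schur functor. Writing $u_+=\max(u,0)$, put
\[
h(\beta)=\sum_{i}(\beta_i-i+1)_+,\qquad h_d(\beta)=\sum_{i}\min\big((\beta_i-i+1)_+,\,d\big).
\]

\subsection{Statements of the main results}

\begin{theoremA}\label{thm:A}
For all $I$ and $W$ as above and every dominant $\beta\in\Z^r$,
\[
H^i(\Gamma,\cP^*\otimes S_\beta K)=0\qquad\text{for } i\neq h_d(\beta).
\]
Moreover, the natural map $\C[\bar z_1,\dots,\bar z_N]\to H^0(\Gamma,\cP)$ is surjective.
\end{theoremA}

For $r=1$ this is essentially the regularity theorem of \cite{GKSX}. The next result is the $N!/k$-theorem in its character form, for any number of removed corners.

\begin{theoremA}\label{thm:B}
Let $1\le a_1<\dots<a_r\le k$, and let $\Sigma$ be the set of sequences $s=(s_1,\dots,s_r)$ of distinct integers with $1\le s_j\le a_j$. Put $\nu_s=\nu_{\{s_1,\dots,s_r\}}$. Then
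\[
\Frob\Big(\bigcap_{s\in\Sigma}\GH_{\nu_s}\Big)=\sum_{s\in\Sigma}\Ht_{\nu_s}\prod_{j=1}^r\ \prod_{i\in[a_j]\setminus\{s_1,\dots,s_j\}}\frac1{1-w_i/w_{s_j}} .
\]
In particular, for the intersection over all $r$-element subsets,
\begin{equation}\label{eq:full}
\Frob\Big(\bigcap_{S}\GH_{\nu_S}\Big)=\sum_{S}\Ht_{\nu_S}\prod_{i\in S,\ j\notin S}\frac1{1-w_j/w_i}.
\end{equation}
The extended Science Fiction conjecture \cite[Conjecture 2.3]{KO} holds.
\end{theoremA}

Put $\zeta_i=w_i^{-1}$. For a partition $\rho$ inside the rectangle with $r$ rows and $d$ columns, the Macdonald piece polynomial of \cite{KO} is
\[
\mathrm I_\rho=(-1)^{|\rho|}\sum_S\frac{s_\rho(\zeta_i:i\in S)\,\prod_{j\notin S}\zeta_j}{\prod_{i\in S,\,j\notin S}(\zeta_j-\zeta_i)}\ \Ht_{\nu_S}.
\]

\begin{theoremA}\label{thm:C}
Let $\alpha_i=d-\rho_{r+1-i}$ and $\lambda^\circ=\lambda\setminus\{c_1,\dots,c_k\}$. Then
\[
(-1)^{|\alpha|-h(\alpha)}\,\mathrm I_\rho=T_{\lambda^\circ}\cdot\Frob\Big(\sgn\otimes H^{h(\alpha)}(\Gamma,\cP^*\otimes S_\alpha K)\Big).
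\]
In particular, the left-hand side is Schur positive, as conjectured by Kim and Oh.
\end{theoremA}

Kim and Oh showed that $T_{\lambda^\circ}^{-1}e^\perp_{N-|\alpha|}\mathrm I_\rho=\nabla s_{\alpha^T}$. Hence Theorem~\ref{thm:C} contains the signed Schur positivity of $\nabla s_\mu$, which was known from the Loehr--Warrington formula \cite{BHMPS} and the positivity of LLT polynomials.

\begin{theoremA}\label{thm:D}
Let $\nu_1,\dots,\nu_k\vdash N$, $k\ge2$, be distinct diagrams obtained by adding one cell to the same diagram. There are bigraded $\Sg_N$-modules $M^A$, indexed by the subsets $A\subsetneq[k]$, and Schur positive functions $\Phi_0,\dots,\Phi_{k-1}$ such that
\[
\sum_i\GH_{\nu_i}=\bigoplus_AM^A,\qquad \GH_{\nu_i}=\bigoplus_{A\not\ni i}M^A,\qquad \Frob(M^A)=\frac{\Phi_{|A|}}{\prod_{i\in A}T_{\nu_i}}.
\]
\end{theoremA}

Here the intersection $M^\emptyset$ need not have dimension $N!/k$. For the three successors of $(2,1)$, formula \eqref{eq:full} gives $s_4+(q+t)s_{31}+qt\,s_{211}$, of dimension $10$.

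Finally, let $\lambda\vdash N+1$ and let $c=(i,j)$ be any cell of $\lambda$. Let $\GH_{\lambda/c}$ be the span of the derivatives of the determinant $\Delta_{\lambda/c}$ built from the other $N$ cells. Put $C_{i,j}=\Frob(\GH_{\lambda/c})$, and $C_{i,j}=0$ for $(i,j)\notin\lambda$. The \emph{shadow} of $c$ is the set of cells $(i',j')\in\lambda$ with $i'\ge i$ and $j'\ge j$. Denote its size by $s(c)$.

\begin{theoremA}\label{thm:E}
The module $\GH_{\lambda/c}$ is the sum of $s(c)$ regular representations of $\Sg_N$. If $a$ and $l$ are the arm and the leg of $c$, then
\[
(q^a-t^l)\,C_{i,j}=(q^{a+1}-t^l)\,C_{i+1,j}+(q^a-t^{l+1})\,C_{i,j+1}-(q^{a+1}-t^{l+1})\,C_{i+1,j+1}.
\]
\end{theoremA}

For a corner $c$ we have $C_{i,j}=\Ht_{\lambda\setminus c}$, so this recursion determines all $C_{i,j}$. We do not treat diagrams with several holes \cite{Av}, nor the heuristics (I.29)(b) and (I.33) of \cite{BG}, which involve the scalar product.

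\subsection{Structure of the paper}

\S\ref{sec:recall} collects the known results that we use. In \S\ref{sec:flag} we prove a vanishing theorem on the parabolic flag Hilbert schemes of Carlsson, Gorsky and Mellit \cite{CGM}. The method, which combines polygraphs with local cohomology, is Haiman's, and the case $r=1$ of Theorem~\ref{thm:push} is due to \cite{GKSX}. What is needed for general $r$ is to control all the tautological quotients of the flag at once. In \S\ref{sec:BWB} we pass from flags to Grassmannians one step at a time, using Bott's theorem to gain cohomological degrees at each step. This proves Theorem~\ref{thm:A}. Theorems~\ref{thm:B}, \ref{thm:C} and~\ref{thm:D} are deduced in \S\ref{sec:inter}, and Theorem~\ref{thm:E} in \S\ref{sec:hole}.

\section{Recollections}\label{sec:recall}

In this section we state the theorems of Haiman and Bott in the form needed below.

\subsection{The Procesi bundle}

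Let $\cB_n$ be the tautological bundle on $H_n$, with fibre $R/I$ at $I$, and put $\cO(1)=\det\cB_n$. The isospectral Hilbert scheme $X_n\subset H_n\times\C^{2n}$ is the reduced scheme of tuples $(I,\bar z_1,\dots,\bar z_n)$ such that $\sum[\bar z_i]$ is the cycle of $I$. The Procesi bundle $\cP_n$ is the direct image of $\cO_{X_n}$ on $H_n$. It is a quotient of $\C[\bar z_1,\dots,\bar z_n]\otimes\cO$. The torus $T=(\C^\times)^2$ acts on $x$ and $y$ with weights $q$ and $t$.

\begin{theorem}[{\cite[\S3]{Ha}}]\label{thm:haiman}
\begin{enumerate}
\item $\cP_n$ is a vector bundle whose fibres are regular representations of $\Sg_n$. Its fibre at $I_\nu$ is the quotient of the polynomial ring by the annihilator of $\Delta_\nu$, and has character $\Ht_\nu$.
\item $\cP_n^*\simeq\sgn\otimes\cP_n\otimes\cO(-1)$.
\item Let $[n]=A\sqcup A'$. Over the open set where $\bar z_i\ne\bar z_{i'}$ for all $i\in A$, $i'\in A'$, the schemes $X_n$ and $X_{|A|}\times X_{|A'|}$ are canonically isomorphic.
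\item The nested Hilbert scheme $H_{n-1,n}$ is smooth of dimension $2n$. The direct image of $\cP_{n-1}$ under the natural map $H_{n-1,n}\to H_n\times\C^2$ is $\cP_n$, on which the functions on $\C^2$ act through one of the points $\bar z_i$.
\end{enumerate}
\end{theorem}

By (1), the fibre $M_J$ of $\cP^*$ at $J\in H_N$ is a subspace of $\C[\bar z_1,\dots,\bar z_N]^*$. The pairing by differentiation identifies $M_{I_\nu}$ with $\GH_\nu$, up to inverting the $T$-weights.

\subsection{Polygraphs}

For a map $f\colon[l]\to[n]$ let $Z_f\subset\C^{2n}\times\C^{2l}$ be the subspace $\{\bar u_a=\bar z_{f(a)},\ a\in[l]\}$. The polygraph is $Z(n,l)=\bigcup_fZ_f$. For $0\le j\le n$ and $0\le e\le l$ let $I(j,e)\subset\C[Z(n,l)]$ be the ideal of the union of the subspaces
\[
Z_f\cap\{x_1=\dots=x_j=0\},\qquad f([e])\cap[j]=\emptyset .
\]
In Haiman's notation this is $I(j,j,e)$. The following is part of his common basis theorem.

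\begin{theorem}[{\cite[Theorem 4.2]{Ha}}]\label{thm:basis}
The ring $\C[Z(n,l)]$ is a free $\C[y_1,\dots,y_n]$-module, and it has a basis such that every $I(j,e)$ is spanned by a subset of this basis.
\end{theorem}

\subsection{Bott's theorem}\label{sec:bott}

Let $K$ be a vector bundle of rank $r$, and let $p$ be the projection from its bundle of full flags $K_1\subset\dots\subset K_r=K$. Put $L_j=K_j/K_{j-1}$. For $\gamma\in\Z^r$ put
\[
L^\gamma=L_r^{\gamma_1}\otimes\dots\otimes L_1^{\gamma_r},\qquad u_i=\gamma_i-i+1.
\]
If two of the $u_i$ coincide, then $Rp_*L^\gamma=0$. Otherwise
\[
Rp_*L^\gamma=S_\beta K[-\mathrm{inv}],\qquad \mathrm{inv}=\#\{i<i':u_i<u_{i'}\},
\]
where $(\beta_i-i+1)_i$ is the decreasing rearrangement of $(u_i)_i$; see \cite[\S4.1]{We}. The bundle $S_{\beta''}(K/K_s)\otimes S_{\beta'}K_s$ has the same direct image as $L^{(\beta'',\beta')}$.

Pieri's rule gives the following estimate.
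\begin{equation}\label{eq:pieri}
\text{If } S_{\beta'}K \text{ occurs in } S_\beta K\otimes K^{\otimes p}\otimes (K^*)^{\otimes p'},\text{ then } h(\beta')\le h(\beta)+p.
\end{equation}

\section{Parabolic flag Hilbert schemes}\label{sec:flag}

In this section $0\le r\le n$ and $N=n-r$. The goal is the vanishing statement of Proposition~\ref{prp:flag}.

\subsection{Definition and dimension estimates}

Let $F$ be the scheme of chains of ideals $I_0\subset I_1\subset\dots\subset I_r$ such that $I_j$ has colength $n-j$ and $xI_r\subset I_0$. Let $\pi\colon F\to H_n$ send a chain to $I_0$. On $F$ we have the bundles
\[
K_j=I_j/I_0,\qquad L_j=I_j/I_{j-1},\qquad Q_j=R/I_j,
\]
and the pullback $\cP$ of $\cP_N$ under $I_r$. The variable $y$ acts on $L_j$ by a function $y_j$. We put $\bar z_j=(0,y_j)$ for $j\le r$, and denote the points of $X_N$ by $\bar z_{r+1},\dots,\bar z_n$.

Let $F^j\subset F$ be the subscheme defined by $yK_j=0$. The smoothness of $F^0=F$ was proved in \cite{CGM}.

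\begin{lemma}\label{lem:smooth}
The scheme $F^j$ is smooth of pure dimension $2n-r-\binom{j+1}2$. Consequently, $F^j\subset F^{j-1}$ is the zero scheme of the regular section $y\colon L_j\to K_j$.
\end{lemma}
\begin{proof}
Fix a flag $K_1\subset\dots\subset K_r\subset B=\C^n$ with stabilizer $\mathsf G\subset\GL(B)$, and put $Q=B/K_r$. Consider the quadruples
\[
X\in\Hom(Q,B),\qquad Y\in\mathrm{Lie}\,\mathsf G\ \text{ with } YK_j=0,\qquad v\in B,\qquad \varphi\in Q^*,
\]
such that $v$ generates $B$ under $X$ and $Y$. Impose the equation $[X,Y]+v\varphi=0$, which takes values in $\Hom(Q,B)$.

Suppose that $\xi\in\Hom(B,Q)$ is orthogonal to the image of its differential. Varying $X$ and $Y$ by elements of $\Hom(Q,B)$, we see that $\xi$ commutes with $X$ and $Y$. Varying $\varphi$, we get $\xi v=0$. Hence $\xi=0$, and the solutions form a smooth scheme of dimension $\dim\mathsf G-\binom{j+1}2+2n-r$. We have $\varphi=0$ on it by \cite[Proposition 2.8]{Na}. So it is a principal $\mathsf G$-bundle over $F^j$.
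\end{proof}

\begin{lemma}\label{lem:dim}
Let $r\ge1$.
\begin{enumerate}
\item The chains for which $I_0$ consists of $n$ points with distinct $y$-coordinates are dense in $F$.
\item The chains for which $I_0$ is supported at one point form a subset of codimension at least $n-1$. For $n\ge4$, the fibres of $\pi$ over such ideals have dimension at most $n-3$.
\item For $n=2,3$, locally over $H_n\times\C^r$, the scheme $F$ is a closed subscheme of $H_n\times\C^r\times\PP^{n-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix the conjugacy class of the operator $X$ by which $x$ acts on $R/I_0$, and put $\kappa=\dim\ker X\ge r$. The centralizer of $X$ acts on $\ker X$ through a parabolic subgroup. So it has finitely many orbits on the flags in $\ker X$. By the Bruhat decomposition, the stabilizer $\mathsf G'$ of any flag contains a torus of dimension $\kappa$. The points of $F$ belonging to one orbit of flags are the free $\mathsf G'$-orbits of pairs $(Y,v)$, where $Y\in\mathrm{Lie}\,\mathsf G'$ and $v$ is cyclic. They form a family of dimension at most $n$.

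(1) It follows that the locus where $X$ has $e$ distinct nonzero eigenvalues has dimension at most $n+e$. Since $e\le n-r$, the locus $e=n-r$ is dense. It is parametrized by $(y_1,\dots,y_r)\in\C^r$ and $n-r$ points with distinct nonzero $x$-coordinates. The claim follows.

(2) The nilpotent cone of $\mathrm{Lie}\,\mathsf G'$ meets the Lie algebra of a torus only in $0$, so its codimension is at least $\kappa$. Hence the chains supported at the origin, with a given $\kappa$, form a set of dimension at most $n-\kappa\le n-r$. Translations along the line $x=0$ add one dimension, which gives the first claim. For $\kappa\ge3$ the same estimate bounds the fibres of $\pi$ by $n-3$. For $\kappa\le2$ a flag is determined by $K_1\in\PP(\ker X)$, so the fibres have dimension at most $1$.

(3) Given $I_{j-1}$ and $y_j$, the lines $L_j$ are parametrized by $\mathrm{Proj}\,\mathrm{Sym}$ of the sheaf $Q_{j-1}^*/(x,y-y_j)Q_{j-1}^*$. Its fibre is dual to the socle of $Q_{j-1}$ at $\bar z_j$. This socle has dimension at most $1$ if $Q_{j-1}$ has length at most $2$, and at most $2$ if it has length $3$.
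\end{proof}

\subsection{A pushforward theorem}

Let $\ell=(\ell_1\ge\dots\ge\ell_l)$ be a sequence of integers between $0$ and $r$. Put
\[
F_\ell=\mathrm{Spec}_F\big(\cP\otimes Q_{\ell_1}\otimes\dots\otimes Q_{\ell_l}\big).
\]
This scheme is finite and flat over $F$, and \'etale over a dense open set. So it is Cohen--Macaulay and reduced. Let $\bar u_a$ be the point coming from the factor $Q_{\ell_a}$. We get a projective morphism
\[
g=(I_0,\bar z,\bar u)\colon F_\ell\longrightarrow H_n\times\C^{2n}\times\C^{2l}.
\]
Let $X_\ell$ be its reduced image. By Lemma~\ref{lem:dim}(1), it is the closure of the set of configurations with distinct $y_i$, with $x_1=\dots=x_r=0$, and with $\bar u_a\in\{\bar z_i:i>\ell_a\}$ for all $a$.

For $b\ge0$ let $Y_\ell\subset Z(n,l+nb)$ be the union of the subspaces $Z_f\cap\{x_1=\dots=x_r=0\}$ with $f(a)>\ell_a$ for all $a\le l$. We divide the last $nb$ points $\bar u_a$ into $b$ groups of $n$.

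\begin{lemma}\label{lem:flat}
\begin{enumerate}
\item The ideal of $Y_\ell$ is $\mathcal I_\ell=\sum_{j=1}^rI(j,e_j)$, where $e_j=\#\{a:\ell_a\ge j\}$.
\item For $b\gg0$, the space $H^0(X_\ell,\cO(b))$ is the part of $\C[Y_\ell]$ that is alternating in each of the $b$ groups.
\item $X_\ell$ is flat over $\C[y_1,\dots,y_n]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Theorem~\ref{thm:basis}, the quotient by $\mathcal I_\ell$ is free over $\C[y_1,\dots,y_n]$. So it suffices to compare the two ideals after inverting all $y_i-y_{i'}$. The subspaces $Z_f$ then become disjoint. On $Z_f$, the ideal $\mathcal I_\ell$ is $(x_1,\dots,x_r)$ if $f(a)>\ell_a$ for all $a\le l$, and it is the unit ideal otherwise.

(2) The sections of $\cO(1)$ coming from $\Lambda^nR$ embed $X_\ell$ into a projective space over $\C^{2n+2l}$. Hence for $b\gg0$ the map
\[
(\Lambda^nR)^{\otimes b}\otimes\C[\bar z_1,\dots,\bar z_n,\bar u_1,\dots,\bar u_l]\longrightarrow H^0(X_\ell,\cO(b))
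\]
is surjective. Its source is the space of polynomials in $\bar z_1,\dots,\bar z_n,\bar u_1,\dots,\bar u_{l+nb}$ that are alternating in each group. Such a polynomial maps to zero if and only if it vanishes at the dense set of configurations above, when each group is set equal to $(\bar z_1,\dots,\bar z_n)$. Since it is alternating, this means that it vanishes on $Y_\ell$.

(3) By (1) and (2), $H^0(X_\ell,\cO(b))$ is a direct summand of a free $\C[y_1,\dots,y_n]$-module for all $b\gg0$.
\end{proof}

\begin{theorem}\label{thm:push}
The natural map $\cO_{X_\ell}\to Rg_*\cO_{F_\ell}$ is an isomorphism.
\end{theorem}
\begin{proof}
We use induction on $n$. If $r=0$ or $n=1$, then $g$ is a closed embedding. The same holds for $n=2$ by Lemma~\ref{lem:dim}(3). Let $n\ge3$ and $r\ge1$. Let $\mathcal C$ be the cone of the map, and let $Z\subset X_\ell$ be the locus $\bar z_1=\dots=\bar z_n$.

\emph{Step 1: $\mathcal C$ is supported on $Z$.}
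Near a point outside $Z$ we may split $[n]=A\sqcup A'$ as in Theorem~\ref{thm:haiman}(3), with both parts nonempty. Each $Q_j$ splits accordingly. Since $L_j$ is supported at $\bar z_j$, the chain splits into two chains, of lengths $|A\cap[r]|$ and $|A'\cap[r]|$. Each $\bar u_a$ belongs to one of the two parts, and this choice is locally constant. Thus $g$ is locally the product of two maps of the same kind, in which $\ell_a$ is replaced by $|A\cap[\ell_a]|$ or by $|A'\cap[\ell_a]|$. The induction hypothesis and the K\"unneth formula apply.

\emph{Step 2: $\mathcal C$ lies in degrees $\ge n-2$.}
The functions $y_i-y_{i+1}$ vanish on $Z$, and by Lemma~\ref{lem:flat}(3) they form a regular sequence on $X_\ell$. The scheme $F_\ell$ is Cohen--Macaulay, and $g^{-1}(Z)$ has codimension at least $n-1$ by Lemma~\ref{lem:dim}(2). So the local cohomology along $Z$ of both $\cO_{X_\ell}$ and $Rg_*\cO_{F_\ell}$ lies in degrees $\ge n-1$. By Step 1, $\mathcal C$ equals its own local cohomology along $Z$. The claim follows.

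\emph{Step 3: $\mathcal C$ lies in degrees $\le n-3$.}
We need $R^ig_*\cO=0$ along $Z$ for $i\ge n-2$. For $n\ge4$ this follows from Lemma~\ref{lem:dim}(2). For $n=3$, by Lemma~\ref{lem:dim}(3), $F_\ell$ is locally over $X_\ell$ a closed subscheme of $X_\ell\times\PP^1$. So $R^1g_*\cO$ is a quotient of $\cO_{X_\ell}\otimes H^1(\PP^1,\cO)=0$.

Steps 2 and 3 give $\mathcal C=0$.
\end{proof}

\subsection{The vanishing on $F$}

We say that a sheaf $\mathcal F$ on a scheme over $H_n$ has \emph{amplitude at most $m$} if its direct images $R^i\pi_*\mathcal F$ on $H_n$ vanish for $i>m$. For $J\subset[r]$ put $L_J=\bigotimes_{j\in J}L_j$.

\begin{proposition}\label{prp:flag}
Let $J\subset[r]$, and let $\mathcal T$ be any tensor product of copies of $Q_0,\dots,Q_r$. Then $\cP\otimes L_J\otimes\mathcal T$ has amplitude at most $0$. Moreover, $\pi_*\cP$ is generated over $\cO_{H_n}$ by the polynomials in $\bar z_1,\dots,\bar z_n$.
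\end{proposition}
\begin{proof}
The last claim is Theorem~\ref{thm:push} for $l=0$. For the first one, replace each $L_j$, $j\in J$, by the complex $Q_{j-1}\to Q_j$. Arrange the factors of $\mathcal T$ by decreasing index. Insert the complex for $j$ after the factors of index $\ge j$ and before those of index $\le j-1$.

The terms of the total complex are indexed by the subsets $J'\subset J$ of positions where $Q_j$ is chosen rather than $Q_{j-1}$. The term $J'$ has degree $|J'|$, and it is the algebra of $F_{\ell(J')}$ for a weakly decreasing sequence $\ell(J')$. By Theorem~\ref{thm:push}, $R\pi_*(\cP\otimes L_J\otimes\mathcal T)$ is computed by the complex with terms $\cO_{X_{\ell(J')}}$ and with signed restriction maps as differentials.

Twist this complex by $\cO(b)$, $b\gg0$, and take global sections. By Lemma~\ref{lem:flat}(2), the result is a direct summand of the similar complex with terms $\C[Y_{\ell(J')}]$. Passing from $\emptyset$ to $J'$ raises $e_j$ by one exactly for $j\in J'$. Hence
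\[
\mathcal I_{\ell(J')}=\mathcal I_{\ell(\emptyset)}+\sum_{j\in J'}\mathcal I_{\ell(\{j\})}.
\]
All these ideals are spanned by subsets of the basis of Theorem~\ref{thm:basis}. So the complex is a direct sum over the basis elements $\epsilon\notin\mathcal I_{\ell(\emptyset)}$. The summand of $\epsilon$ is the augmented cochain complex of the simplex with vertex set $\{j\in J:\epsilon\notin\mathcal I_{\ell(\{j\})}\}$. It has no cohomology in positive degrees.
\end{proof}

\section{The Borel--Weil--Bott theorem}\label{sec:BWB}

In this section we prove Theorem~\ref{thm:A}. We keep the notation of \S\ref{sec:flag}.

\subsection{From flags to socle subspaces}

Let $G^j$ be the scheme obtained from $F^j$ by forgetting $I_1,\dots,I_{j-1}$. Since $x$ and $y$ kill $K_j$, the map $p\colon F^j\to G^j$ is the bundle of full flags of $K_j$. A bundle on $G^j$ therefore has the same direct images on $H_n$ as its pullback to $F^j$.

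\begin{proposition}\label{prp:descent}
Let $0\le j\le r$ and $J\subset\{j+1,\dots,r\}$. Let $\beta\in\Z^j$ be dominant, and let $\mathcal T$ be a tensor product of copies of $Q_j,\dots,Q_r$. Then on $F^j$ the bundle
\[
\cP\otimes\det K_j\otimes S_\beta K_j\otimes L_J\otimes\mathcal T
\]
has amplitude at most $h(\beta)$. Moreover, $\pi_*(\cP|_{F^j})$ is generated by the polynomials in $\bar z_1,\dots,\bar z_n$.
\end{proposition}
\begin{proof}
We use induction on $j$. The case $j=0$ is Proposition~\ref{prp:flag}. For $j\ge1$, a dominant $\beta'\in\Z^{j-1}$ and $m\ge0$, put
\[
\mathcal G(\beta',m)=\cP\otimes\det K_j\otimes S_{\beta'}K_{j-1}\otimes L_j^m\otimes L_J\otimes\mathcal T .
\]

\emph{Step 1: $\mathcal G(\beta',m)$ has amplitude at most $h(\beta')+m$ on $F^{j-1}$.}
We have $\det K_j\otimes L_J=\det K_{j-1}\otimes L_{J\cup\{j\}}$. The bundle $L_j^m$ has a right resolution of length $m$ by sums of tensor products of $Q_{j-1}$ and $Q_j$. Now apply the induction hypothesis.

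\emph{Step 2: the same bound holds on $F^j$.}
By Lemma~\ref{lem:smooth}, $\cO_{F^j}$ has a Koszul resolution on $F^{j-1}$, with the term $\Lambda^e(L_j\otimes K_j^*)$ in degree $-e$. This term is an extension of the bundles
\begin{equation}\label{eq:pieces}
L_j^{e'}\otimes\Lambda^{e'}K_{j-1}^*,\qquad e'\in\{e-1,e\}.
\end{equation}
By Step 1 and \eqref{eq:pieri}, its product with $\mathcal G(\beta',m)$ has amplitude at most $h(\beta')+m+e$. The claim follows.

\emph{Step 3: Bott's theorem.}
The bundle $\det K_j^{-1}=\det Q_j\otimes\pi^*\cO(-1)$ is, up to a pullback from $H_n$, a direct summand of a tensor power of $Q_j$. Absorbing its powers into $\mathcal T$ reduces the case $\beta_1<0$ to the case $\beta_1=0$, and $h(\beta)=0$ in both cases. So assume $\beta_1\ge0$. Let $i$ be the largest index with $\beta_i\ge i-1$, and put
\[
m=\beta_i-i+1,\qquad \beta'=(\beta_1+1,\dots,\beta_{i-1}+1,\beta_{i+1},\dots,\beta_j).
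\]
Since $\beta_s\le s-2$ for $s>i$, we have $h(\beta')+m=h(\beta)+i-1$. By \S\ref{sec:bott},
\[
Rp_*\big(L_j^m\otimes S_{\beta'}K_{j-1}\big)=S_\beta K_j[-(i-1)].
\]
All the other factors of $\mathcal G(\beta',m)$ come from $G^j$. So Step 2 gives the required bound $h(\beta')+m-(i-1)=h(\beta)$.

\emph{Step 4: generation.}
We claim that on $F^{j-1}$ the product of $\cP$ with the bundle \eqref{eq:pieces} has amplitude at most $(e'-1)_+$. Indeed, $\Lambda^{e'}K_{j-1}^*=\det K_{j-1}\otimes S_{\beta'}K_{j-1}$ with $h(\beta')=0$. If $e'\ge1$, one factor $L_j$ serves as $L_J$, and the other $e'-1$ are resolved as in Step 1. Thus the $e$-th Koszul term, multiplied by $\cP$, has amplitude at most $e-1$ for $e\ge1$. Hence $\pi_*(\cP|_{F^{j-1}})\to\pi_*(\cP|_{F^j})$ is surjective.
\end{proof}

\subsection{Restriction to a Grassmannian}

The scheme $G=G^r$ parametrizes an ideal $I_0\in H_n$ together with an $r$-dimensional subspace $K\subset R/I_0$ killed by $x$ and $y$. It contains $\Gamma$. By Theorem~\ref{thm:haiman}(2), on $\Gamma$ we have $\cP^*\simeq\cP\otimes\det K$, if the group actions are ignored.

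\begin{proposition}\label{prp:fibre}
We have $H^i(\Gamma,\cP^*\otimes S_\beta K)=0$ for $i>h(\beta)$, and $H^0(\Gamma,\cP)$ is spanned by the images of polynomials.
\end{proposition}
\begin{proof}
Choose an affine neighbourhood $U$ of $I$ in $H_n$ on which $\cB_n$ is trivial and the point $I$ is cut out by $2n$ functions. Put $B=R/I$. We work inside $U\times\Gr(r,B)$.

The map $\cB_n\oplus\cB_n\oplus\cO\to\cB_n$, $(b_1,b_2,c)\mapsto yb_1-xb_2+c$, is surjective. Its kernel $\mathcal W$ is a bundle of rank $n+1$. The scheme $G_U$ is the zero scheme of $(x,y,0)\colon K\to\mathcal W$. This section is regular, because $\dim G=2n-r-r^2$ by Lemma~\ref{lem:smooth}. On the other hand, $\cO_\Gamma$ has a Koszul resolution $\Lambda^\bullet\mathcal N$, where
\[
\mathcal N=\cO^{2n}\oplus \big(K\otimes(B/W)^*\big).
\]
Let $\mathcal C$ be the restriction of this resolution to $G_U$. It computes $\cO_{G_U}\otimes^L\cO_\Gamma$. The section defining $G_U$ vanishes on $\Gamma$, so the cohomology sheaves of $\mathcal C$ are
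\[
\mathcal H^{-p}(\mathcal C)=\Lambda^p(K\otimes\mathcal W^*)|_\Gamma .
\]
Note that $\mathcal W$ is trivial on $\Gamma$.

Put $\mathcal F_\beta=\cP\otimes\det K\otimes S_\beta K$. Let $e\ge0$ be the least integer such that $H^i(\Gamma,\mathcal F_\beta)=0$ for all $\beta$ and all $i>h(\beta)+e$. By Proposition~\ref{prp:descent} and \eqref{eq:pieri},
\[
\mathbb H^i(\mathcal F_\beta\otimes\mathcal C)=0\qquad\text{for } i>h(\beta).
\]
By the definition of $e$ and \eqref{eq:pieri},
\[
\mathbb H^i(\mathcal F_\beta\otimes\tau_{<0}\mathcal C)=0\qquad\text{for } i>h(\beta)+e.
\]
If $e>0$, the triangle $\tau_{<0}\mathcal C\to\mathcal C\to\cO_\Gamma$ gives $H^{h(\beta)+e}(\Gamma,\mathcal F_\beta)=0$ for all $\beta$. This contradicts the minimality of $e$. So $e=0$.

Next, $\cP=\mathcal F_{(-1,\dots,-1)}$ and $\cP\otimes K=\mathcal F_{(0,-1,\dots,-1)}$. By \eqref{eq:pieri}, the bundle $\cP\otimes K^{\otimes p}$ has no cohomology in degrees above $(p-1)_+$, both on $G_U$ and on $\Gamma$. Therefore both maps
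\[
H^0(G_U,\cP)\to\mathbb H^0(\cP\otimes\mathcal C)\to H^0(\Gamma,\cP)
\]
are surjective. It remains to apply the last claim of Proposition~\ref{prp:descent}, noting that $\bar z_1=\dots=\bar z_r=0$ on $G$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

\emph{Vanishing above $h_d(\beta)$.}
Let $s$ be the number of indices with $\beta_i-i+1>d$. For $s=0$ we use Proposition~\ref{prp:fibre}, and for $s=r$ we have $h_d(\beta)=\dim\Gamma$. Otherwise consider the variety of pairs $K'\subset K\subset W$ with $\dim K'=s$, and the bundle
\[
\mathcal M=S_{\beta''}(K/K')\otimes S_{\beta'}K',\qquad \beta'=(\beta_i+r-s)_{i\le s},\quad \beta''=(\beta_i-s)_{i>s}.
\]
By \S\ref{sec:bott}, its direct image on $\Gamma$ is $S_\beta K[-s(r-s)]$.

Now project to $\Gr(s,W)$ instead. The fibre over $K'$ is the Grassmannian $\Gr(r-s,W/K')$ attached to the ideal $I+K'$. By Proposition~\ref{prp:fibre}, the cohomology of $\cP^*\otimes\mathcal M$ on it vanishes above $h(\beta'')=\sum_{i>s}(\beta_i-i+1)_+$. The base has dimension $s(k-s)$. So the cohomology of $\cP^*\otimes S_\beta K$ vanishes above
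\[
h(\beta'')+s(k-s)-s(r-s)=h(\beta'')+sd=h_d(\beta).
\]

\emph{Vanishing below $h_d(\beta)$.}
The canonical bundle of $\Gamma$ is $(\det K)^k$, and $\cP\simeq\cP^*\otimes\det K^{-1}$. By Serre duality, $H^i(\cP^*\otimes S_\beta K)$ is dual to $H^{rd-i}(\cP^*\otimes S_{\beta^\vee}K)$, where $\beta^\vee_i=k-1-\beta_{r+1-i}$. For $i'=r+1-i$ we have $\beta^\vee_i-i+1=d-(\beta_{i'}-i'+1)$. Hence $h_d(\beta^\vee)=rd-h_d(\beta)$, and the first part applies to $\beta^\vee$.

The surjectivity is part of Proposition~\ref{prp:fibre}. \qed

\section{Intersections of Garsia--Haiman modules}\label{sec:inter}

In this section we deduce Theorems~\ref{thm:B}, \ref{thm:C} and~\ref{thm:D}. The passage from cohomology to characters by localization follows \cite{GKSX}.

\subsection{Projective spaces}

Suppose that $r=1$ or $d=1$. Then $\Gamma=\PP(E)$, with $E=W$ or $E=W^*$ respectively. Let $\cQ=(E\otimes\cO)/\cO(-1)$. For $r=1$, compare the following statement with \cite{GKSX}.

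\begin{proposition}\label{prp:split}
There are $\Sg_N$-modules $U_p$ with $\cP|_\Gamma\simeq\bigoplus_{p=0}^{k-1}U_p\otimes\Lambda^p\cQ$. If $I$ and $W$ are $T$-stable, the isomorphism can be chosen $T$-equivariant. The space $\bigoplus_pU_p^*\otimes\Lambda^pE^*$ embeds into $\C[\bar z_1,\dots,\bar z_N]^*$ in such a way that
\begin{equation}\label{eq:fibres}
M_{[e]}=\bigoplus_pU_p^*\otimes\Lambda^p(e^\perp)\qquad\text{for all }[e]\in\PP(E).
\end{equation}
\end{proposition}
\begin{proof}
In both cases $\cO(-1)\simeq\det K$, and $h_d(p,\dots,p)=p$ for $0\le p\le k-1$. By Theorem~\ref{thm:A}, the cohomology of $\cP^*(-p)$ sits in degree $p$. So Beilinson's spectral sequence \cite{Be} gives a filtration of $\cP^*$ with quotients $H^p(\cP^*(-p))\otimes\Lambda^p\cQ^*$. There is no $\mathrm{Ext}^1$ between the bundles $\Lambda^p\cQ^*=\Omega^p(p)$, so the filtration splits. It splits equivariantly because the groups are reductive. The polynomial ring surjects onto $H^0(\Gamma,\cP)=\bigoplus_pU_p\otimes\Lambda^pE$ by Theorem~\ref{thm:A}. Dualizing gives \eqref{eq:fibres}.
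\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $\lambda=\nu_1\cup\dots\cup\nu_k$, let $c_1,\dots,c_k$ be the added cells, and take $r=k-1$. Then $E=W^*$ has a weight basis whose $i$-th vector corresponds to the point $I_{\nu_i}$. Its weight $w_i^{-1}$ is $T_{\nu_i}^{-1}$ times a monomial independent of $i$. Let $M^A$ be the product of $U_{|A|}^*$ with the wedge of the dual basis vectors indexed by $A$. All the claims follow from \eqref{eq:fibres}.
\end{proof}

\subsection{Schubert varieties}

From now on $I=I_\lambda$, and $W$ has the basis $e_1,\dots,e_k$ of corner monomials. Put $W_a=\langle e_1,\dots,e_a\rangle$. For $a_1<\dots<a_r$ let $\widetilde\Omega$ be the variety of flags $K_1\subset\dots\subset K_r$ with $\dim K_j=j$ and $K_j\subset W_{a_j}$. It is a tower of projective bundles. It is the Kempf--Laksov resolution \cite{KL} of the Schubert variety $\Omega\subset\Gamma$ consisting of the possible $K_r$.

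\begin{proposition}\label{prp:schubert}
We have $H^i(\widetilde\Omega,\cP^*)=0$ for $i>0$, and $H^0(\widetilde\Omega,\cP^*)=\bigcap_{s\in\Sigma}M_{I_{\nu_s}}$.
\end{proposition}
\begin{proof}
\emph{Step 1: vanishing.}
Let $\mathrm{Fl}$ be the bundle of full flags of $K$ over $\Gamma$. The subvariety $\widetilde\Omega\subset\mathrm{Fl}$ is cut out successively by the regular sections $L_j\to W/W_{a_j}$, $j=1,\dots,r$. In view of the Koszul resolutions, it suffices to show that
\[
H^i(\mathrm{Fl},\cP^*\otimes L^\gamma)=0\qquad\text{for }\gamma\in\Z_{\ge0}^r\text{ and } i>|\gamma|.
\]
In the notation of \S\ref{sec:bott} we may assume that the $u_i$ are distinct. By Theorem~\ref{thm:A}, the cohomology sits in a degree not exceeding
\[
h(\beta)+\mathrm{inv}=\sum_{j}\Big((u_j)_++\#\{i<j:u_i<u_j\}\Big).
\]
For $i<j$ we have $u_i>1-j$, while $u_j=\gamma_j+1-j$. Hence $\#\{i<j:u_i<u_j\}\le\min(j-1,\gamma_j)$. Since $(u_j)_++\min(j-1,\gamma_j)=\gamma_j$, the sum is at most $|\gamma|$.

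\emph{Step 2: sections.}
The bundle $\cP^*$ is a subbundle of a trivial one. So $H^0(\widetilde\Omega,\cP^*)$ is the intersection of the spaces $M_K$ over all $K\in\Omega$. Let $\xi$ belong to $M_{I_{\nu_s}}$ for all $s\in\Sigma$, and put $D=\{K\in\Gamma:\xi\in M_K\}$.

Every line in $\Gamma$ has the form $\Gr(1,K''/K')$ for an ideal $I+K'$, with $\dim K''/K'=2$. By \eqref{eq:fibres} with $k=2$, if $D$ contains two points of a line, then it contains the whole line. Consider the tuples $(v_1,\dots,v_r)\in W_{a_1}\times\dots\times W_{a_r}$ such that $v_1\wedge\dots\wedge v_r$ is zero or represents a point of $D$. We have just shown that this set is closed under linear combinations in each argument. It contains all tuples of basis vectors, hence all tuples. So $\Omega\subset D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For an equivariant bundle $\mathcal E$ on a projective variety $Y$ let $\chi^\vee(Y,\mathcal E)$ be the character of $\sum_i(-1)^iH^i(Y,\mathcal E^*)^*$. By Proposition~\ref{prp:schubert}, the Frobenius characteristic of the intersection is $\chi^\vee(\widetilde\Omega,\cP)$.

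The $T$-fixed points of $\widetilde\Omega$ are the sequences $s\in\Sigma$. The tangent weights at $s$ are $w_i/w_{s_j}$, with $i\in[a_j]\setminus\{s_1,\dots,s_j\}$. The localization formula gives the first identity. Schubert varieties have rational singularities \cite{BK}, so $\chi^\vee(\widetilde\Omega,\cP)=\chi^\vee(\Omega,\cP)$. For $\Omega=\Gamma$, localization on $\Gamma$ gives \eqref{eq:full}.

It remains to compare this with the formulation of Kim and Oh. They fix $S=\{i_1<\dots<i_r\}$, with complement $\{j_1<\dots<j_d\}$, and a partition $\rho$ in the $r\times d$ rectangle. Let $\Omega_\rho$ be the closure of the set of subspaces spanned by vectors
\[
e_{i_a}+\sum_{b\le\rho_a}A_{ab}\,e_{j_b},\qquad a=1,\dots,r.
\]
It is a Schubert variety for a suitable numbering of the corners. Its coordinate points correspond to the minors of $(A_{ab})$ that do not vanish identically. They form exactly the family $S(\rho)$ over which the intersection is taken in \cite{KO}.

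By \cite[Lemma 2.1]{KO}, at every fixed point the character of $\cP$ equals that of $\sum_\sigma\mathrm I_\sigma\,\mathcal E_\sigma$. Here $\sigma$ runs over the partitions in the rectangle, $\mathcal E_\sigma=S_{\tilde\sigma}(W/K)^*\otimes\det(W/K)$, and $\tilde\sigma$ is the transposed complement of $\sigma$. Therefore
\[
\chi^\vee(\Omega_\rho,\cP)=\sum_\sigma\mathrm I_\sigma\,\chi^\vee(\Omega_\rho,\mathcal E_\sigma).
\]
The conjectured formula is $\sum_\sigma\mathrm I_\sigma\,\pi_\rho(\mathcal E_\sigma|_S)$. In it the $\zeta_i$ are treated as independent variables and specialized at the end. The operator $\pi_\rho$ is the product, over the cells $(a,b)$ of $\rho$, of the operators $\pi_{i_a,j_b}$, where
\[
\pi_{i,j}f=\frac{\zeta_jf-\zeta_i\,f|_{\zeta_i\leftrightarrow\zeta_j}}{\zeta_j-\zeta_i}.
\]
The factors are applied in an order in which $\rho$ grows cell by cell.

Let $\rho^+=\rho\cup\{(a,b)\}$. The variety $\Omega_\rho$ is stable under $e_{j_b}\mapsto e_{j_b}+ce_{i_a}$, as one sees by subtracting multiples of the $a$-th vector from the preceding ones. So it is stable under a Borel subgroup $\mathsf B$ of $\GL_2=\GL\langle e_{i_a},e_{j_b}\rangle$. The opposite root subgroup changes only the entry $A_{ab}$. Hence $\GL_2\times^{\mathsf B}\Omega_\rho\to\Omega_{\rho^+}$ is birational, and both sides have rational singularities. For a $\GL(W)$-equivariant bundle $\mathcal E$, localization on $\GL_2/\mathsf B$ gives
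\[
\chi^\vee(\Omega_{\rho^+},\mathcal E)=\pi_{i_a,j_b}\,\chi^\vee(\Omega_\rho,\mathcal E).
\]
Since $\Omega_\emptyset$ is the point $S$, the two formulas agree.
\end{proof}

\subsection{Macdonald piece polynomials}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Theorem~\ref{thm:haiman}(2), the fibre of $\sgn\otimes\cP^*$ at $I_{\nu_S}$ has character $T_{\lambda^\circ}^{-1}\Ht_{\nu_S}\prod_{j\notin S}\zeta_j$. The cotangent weights of $\Gamma$ at this point are $\zeta_j/\zeta_i$, with $i\in S$ and $j\notin S$. Moreover,
\[
s_\alpha(w_i:i\in S)\prod_{i\in S}\zeta_i^d=s_\rho(\zeta_i:i\in S).
\]
The localization formula therefore gives
\[
T_{\lambda^\circ}\sum_i(-1)^i\,\Frob\big(\sgn\otimes H^i(\Gamma,\cP^*\otimes S_\alpha K)\big)=(-1)^{rd-|\rho|}\,\mathrm I_\rho=(-1)^{|\alpha|}\,\mathrm I_\rho .
\]
Since $\alpha_1\le d$, we have $h_d(\alpha)=h(\alpha)$. By Theorem~\ref{thm:A}, only the term $i=h(\alpha)$ survives.

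Finally, our sign is the one conjectured in \cite{KO}. Indeed, it is shown there that the conjectured sign makes $e^\perp_{N-|\alpha|}\mathrm I_\rho$ a nonzero monomial positive function, and $e^\perp_{N-|\alpha|}$ preserves Schur positivity.
\end{proof}

\section{Diagrams with one hole}\label{sec:hole}

In this section we prove Theorem~\ref{thm:E}. Now $r=1$, $\lambda\vdash n=N+1$, and $c_1,\dots,c_k$ are \emph{all} the corners of $\lambda$, numbered from left to right. Put $B=R/I_\lambda$. Proposition~\ref{prp:split} provides bigraded $\Sg_N$-modules $U_0,\dots,U_{k-1}$. (If $k=1$, then $\Gamma$ is a point and $U_0$ is the fibre of $\cP$.)

Let $P_\lambda$ be the fibre of $\cP_n$ at $I_\lambda$. We view it as an $R$-module through $\bar z_1$, with $\Sg_N$ permuting the other points. Let $f=x^iy^j$ be the monomial of a cell $c$. The polynomial $f(\partial_{\bar z_1})\Delta_\lambda$ is translation invariant, and its restriction to $\bar z_1=0$ is a nonzero multiple of $\Delta_{\lambda/c}$. This restriction therefore identifies the span of its derivatives with $\GH_{\lambda/c}$. Hence
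\begin{equation}\label{eq:ann}
C_{i,j}=\Frob\big(P_\lambda/\mathrm{Ann}(f)\big).
\end{equation}

\subsection{A presentation of $P_\lambda$}

Let $v_1,\dots,v_k$ be the basis of $W^*$ dual to the corners, and let $\Phi=R\otimes W^*$. The $R$-module $B^*$ is generated by the functionals dual to the corners, so we have a surjection $\Phi\to B^*$. For a cell $c\in\Z_{\ge0}^2$ with monomial $f$, let $\mathcal K_c$ be the kernel of $\Phi\to B^*\to(fB)^*$. Put
\[
\mathsf N_c=\bigoplus_{b=1}^kU_{k-b}\otimes\det W\otimes\big(\Lambda^b\Phi/\Lambda^b\mathcal K_c\big),
\]
where $\Lambda^b\mathcal K_c$ stands for its image in $\Lambda^b\Phi$. For $c\notin\lambda$ this module is zero.

Cokernels of exterior powers of this kind appear, for a generic matrix, in \cite{BLV}. A local comparison of the Procesi bundle with the exterior powers of $\cQ$ is also used in \cite{GKSX}.

\begin{lemma}\label{lem:present}
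There is a surjection of bigraded $R\times\Sg_N$-modules $\mathsf N_{(0,0)}\to P_\lambda$.
\end{lemma}
\begin{proof}
\emph{Step 1: local equations.}
Let $(u,v)$ be the coordinates on $\C^2$. On $H_n\times\C^2$ consider the map $(x-u,y-v,0)\colon\cB_n\to\mathcal W$, where $\mathcal W$ is defined as in Proposition~\ref{prp:fibre} with $x-u,y-v$ in place of $x,y$. On a $T$-stable affine neighbourhood $\mathcal U$ of $(I_\lambda,0)$, this map is equivariantly the direct sum of an isomorphism and a map
\[
\varphi\colon W\otimes\cO\to W'\otimes\cO,\qquad\dim W'=k+1,
\]
that vanishes at $(I_\lambda,0)$.

The part $\mathcal Z$ of $H_{N,n}$ over $\mathcal U$ is the zero scheme of $\varphi\colon\cO(-1)\to W'\otimes\cO$ in $\mathcal U\times\PP(W)$. This section is regular by Theorem~\ref{thm:haiman}(4). The fibre of $\mathcal Z$ over $(I_\lambda,0)$ is $\Gamma=\PP(W)$. On $\{I_\lambda\}\times\C^2$ the cokernel of the transpose $\varphi^T$ is $B^*$, and its image is $\mathcal K_{(0,0)}$.

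\emph{Step 2: the splitting extends.}
The conormal bundle $\mathcal N$ of $\Gamma$ in $\mathcal Z$ is the quotient of a trivial bundle by the subbundle $W'^*\otimes\cO(-1)$. So $\mathrm{Sym}^m\mathcal N$ has a left resolution with a sum of copies of $\cO(-e)$ in degree $-e$. The bundle $\Lambda^p\cQ^*$ has a left resolution with a sum of copies of $\cO(-1-e)$ in degree $-e$. Hence $\Lambda^p\cQ^*\otimes\cP\otimes\mathrm{Sym}^m\mathcal N$ has a left resolution with a sum of copies of $\cP^*(-e)$ in degree $-e$. By Theorem~\ref{thm:A}, it has no $H^1$.

By the theorem on formal functions, the isomorphism of Proposition~\ref{prp:split} extends to a morphism $\bigoplus_pU_p\otimes\Lambda^p\cQ\to\cP$ on $\mathcal Z$, which we may choose equivariant. It is an isomorphism over a neighbourhood of $(I_\lambda,0)$. By Theorem~\ref{thm:haiman}(4), $P_\lambda$ is the restriction to $\{I_\lambda\}\times\C^2$ of the $\cO(\mathcal U)$-module $\bigoplus_pU_p\otimes H^0(\mathcal Z,\Lambda^p\cQ)$.

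\emph{Step 3: generators and relations.}
We have $H^e(\PP(W),\Lambda^p\cQ(-e))=0$ for $e>0$. The Koszul resolution of $\cO_{\mathcal Z}$ then shows that $H^0(\mathcal Z,\Lambda^p\cQ)$ is generated by $\Lambda^pW=\det W\otimes\Lambda^{k-p}W^*$. The kernel of the bundle map $\Lambda^pW\otimes\cO\to\Lambda^p\cQ$ is $\det W\otimes\Lambda^{k-p}\cQ^*$, and on $\mathcal Z$ the map $\varphi^T$ takes values in $\cQ^*$. So $H^0(\mathcal Z,\Lambda^p\cQ)$ is a quotient of $\det W\otimes\mathrm{coker}\,\Lambda^{k-p}\varphi^T$. Restricting to $\{I_\lambda\}\times\C^2$ gives the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:E}}

Let $c=(i,j)\in\lambda$ have arm $a$ and leg $l$. The module $\Phi/\mathcal K_c=(fB)^*$ has a basis indexed by the shadow of $c$. The variable $x$ moves a cell one step to the left, and $y$ moves it one step down; the result is zero if it leaves the shadow.

\emph{Step 1: exact sequences.}
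The quotient $\mathcal K_{(i+1,j)}/\mathcal K_{(i,j)}$ is spanned by the first column of the shadow. It is generated by the top cell of this column and is killed by $x$. Therefore $x\,\Lambda^b\mathcal K_{(i+1,j)}\subset\Lambda^b\mathcal K_{(i,j)}$, and we get an exact sequence
\begin{equation}\label{eq:xseq}
\mathsf N_{(i+1,j)}\xrightarrow{\ x\ }\mathsf N_{(i,j)}\longrightarrow\mathsf N_{(i,j)}/x\mathsf N_{(i,j)}\longrightarrow0.
\end{equation}

Let $\eta_m$ be the number of rows of the shadow that end in the column of $c_m$, so that $\sum_m\eta_m=l+1$. The module $(fB)^*/x(fB)^*$ has a basis indexed by the ends of the rows. So the image of $\mathcal K_c$ in $\Phi/x\Phi$ is $\bigoplus_my^{\eta_m}\C[y]v_m$. Writing $v_A=\bigwedge_{m\in A}v_m$ and $\eta_A=\sum_{m\in A}\eta_m$, we obtain
\begin{equation}\label{eq:modx}
\mathsf N_c/x\mathsf N_c=\bigoplus_{\emptyset\neq A\subset[k]}U_{k-|A|}\otimes\det W\otimes v_A\,\C[y]/(y^{\eta_A}).
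\end{equation}
As an $\Sg_N$-module this is $l+1$ copies of $\bigoplus_pU_p^{\oplus\binom{k-1}p}$. The latter is a fibre of $\cP$, hence a regular representation. The same statements hold with $x$ and $y$ interchanged.

\emph{Step 2: the dimension count.}
By Step 1, $\dim\mathsf N_c\le s(c)\,N!$. Equality holds if and only if the maps $x$ in \eqref{eq:xseq} are injective at $c$ and at all cells to its right. It is likewise equivalent to the injectivity of the maps $y$ at $c$ and at all cells above it.

By Lemma~\ref{lem:present}, $\dim\mathsf N_{(0,0)}\ge n!=s(0,0)\,N!$. So $\mathsf N_{(0,0)}=P_\lambda$, and equality holds at $(0,0)$. It then holds at every cell of the first column, and hence along every row. Thus all the maps $x$ and $y$ are injective. Multiplication by $f$ embeds $\mathsf N_c$ into $P_\lambda$, that is, $\mathsf N_c=P_\lambda/\mathrm{Ann}(f)$. By \eqref{eq:ann} and \eqref{eq:modx}, $\GH_{\lambda/c}$ is the sum of $s(c)$ regular representations.

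\emph{Step 3: the recursion.}
Put $\psi_b=\Frob(U_{k-b}\otimes\det W)$. By Step 2, the character of \eqref{eq:modx} is $C_{i,j}-qC_{i+1,j}$. Let $c_{e'},\dots,c_e$ be the corners lying in the shadow of $c$. Replacing $(i,j)$ by $(i,j+1)$ lowers $\eta_e$ by one and keeps the other $\eta_m$. Hence
\[
\mathsf A^x:=(C_{i,j}-qC_{i+1,j})-(C_{i,j+1}-qC_{i+1,j+1})=t^{-1}\sum_{A\ni e}\psi_{|A|}\prod_{m\in A}\frac{t^{\eta_m}}{w_m}.
\]
Similarly, let $\eta'_m$ be the number of columns of the shadow that end in the row of $c_m$. Then
\[
\mathsf A^y:=(C_{i,j}-tC_{i,j+1})-(C_{i+1,j}-tC_{i+1,j+1})=q^{-1}\sum_{A\ni e'}\psi_{|A|}\prod_{m\in A}\frac{q^{\eta'_m}}{w_m}.
\]

For a corner outside the shadow, $\eta_m=\eta'_m=0$. For $e'\le m<e$, both $w_mt^{-\eta_m}$ and $w_{m+1}q^{-\eta'_{m+1}}$ equal the weight of the cell in the column of $c_m$ and the row of $c_{m+1}$. So the multisets $\{t^{\eta_m}/w_m\}_{m\ne e}$ and $\{q^{\eta'_m}/w_m\}_{m\ne e'}$ coincide. The remaining factors are
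\[
t^{\eta_e-1}/w_e=q^{-i-a}t^{-j},\qquad q^{\eta'_{e'}-1}/w_{e'}=q^{-i}t^{-j-l}.
\]
Therefore $q^a\mathsf A^x=t^l\mathsf A^y$. This is the ``crucial identity'' conjectured in \cite{BBGHT}, and expanding it gives the recursion of Theorem~\ref{thm:E}. \qed

\begin{thebibliography}{BBGHT}

\bibitem[Av]{Av} J.-C. Aval, \emph{On certain spaces of lattice diagram polynomials}, arXiv:0711.0900.

\bibitem[Be]{Be} A. Beilinson, \emph{Coherent sheaves on $\PP^n$ and problems of linear algebra}, Funct. Anal. Appl. 12 (1978), 214--216.

\bibitem[BBGHT]{BBGHT} F. Bergeron, N. Bergeron, A. Garsia, M. Haiman, G. Tesler, \emph{Lattice diagram polynomials and extended Pieri rules}, Adv. Math. 142 (1999), 244--334.

\bibitem[BG]{BG} F. Bergeron, A. Garsia, \emph{Science Fiction and Macdonald's polynomials}, arXiv:math/9809128.

\bibitem[BHMPS]{BHMPS} J. Blasiak, M. Haiman, J. Morse, A. Pun, G. Seelinger, \emph{Dens, nests and the Loehr--Warrington conjecture}, arXiv:2112.07070.

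\bibitem[BK]{BK} M. Brion, S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

\bibitem[BLV]{BLV} R.-O. Buchweitz, G. Leuschke, M. Van den Bergh, \emph{Non-commutative desingularization of determinantal varieties I}, Invent. Math. 182 (2010), 47--115.

\bibitem[CGM]{CGM} E. Carlsson, E. Gorsky, A. Mellit, \emph{The $\mathbb A_{q,t}$ algebra and parabolic flag Hilbert schemes}, Math. Ann. 376 (2020), 1303--1336.

\bibitem[GKSX]{GKSX} P. L. Guo, M. Kang, C. Su, R. Xiong, \emph{Macdonald intersections and the $N!/k$ conjecture}, arXiv:2611.09638.

\bibitem[GKX]{GKX} P. L. Guo, M. Kang, R. Xiong, \emph{A solution to Butler's positivity conjecture}, arXiv:2608.11543.

\bibitem[Ha]{Ha} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001), 941--1006.

\bibitem[KL]{KL} G. Kempf, D. Laksov, \emph{The determinantal formula of Schubert calculus}, Acta Math. 132 (1974), 153--162.

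\bibitem[KM]{KM} A. Khoroshkin, Ie. Makedonskyi, \emph{On fusion product and $N!/k$-conjecture}, arXiv:2610.07461.

\bibitem[KM2]{KM2} A. Khoroshkin, Ie. Makedonskyi, \emph{Generalized parabolic Demazure modules and the $N!/2$-conjecture for two-row diagrams}, arXiv:2611.02749.

\bibitem[KO]{KO} D. Kim, J. Oh, \emph{Extending the Science Fiction and the Loehr--Warrington formula}, arXiv:2409.01041.

\bibitem[Na]{Na} H. Nakajima, \emph{Lectures on Hilbert schemes of points on surfaces}, Amer. Math. Soc., 1999.

\bibitem[We]{We} J. Weyman, \emph{Cohomology of vector bundles and syzygies}, Cambridge Univ. Press, 2003.

\end{thebibliography}

\end{document}
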